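\documentclass[reqno,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{nrem}[thm]{Notational Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\p}{\mathbb P}
\newcommand{\caF}{\mathcal F}\newcommand{\caB}{\mathcal B}\newcommand{\caP}{\mathcal P}
\newcommand{\caR}{\mathcal R}\newcommand{\caK}{\mathcal K}\newcommand{\caN}{\mathcal N}
\newcommand{\dd}{\mathrm d}\newcommand{\yb}{\bar y}
\newcommand{\lp}{\preccurlyeq}\newcommand{\gp}{\succcurlyeq}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\var}{var}\DeclareMathOperator{\cov}{cov}

\title{Fluctuations of the ground state energy of a spherical spin glass\\
with full replica symmetry breaking}
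\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We add to the spherical Sherrington--Kirkpatrick Hamiltonian an independent $p$-spin interaction of fixed strength, in a range where replica symmetry is fully broken. For large even $p$ we prove that the ground state energy fluctuates on the scale $N^{(p-3)/(3(p-2))}$, and we identify its limiting distribution. The limit is the renormalized maximum of a quadratic form whose eigenvalues are the $\mathrm{Airy}_1$ points, plus an independent Gaussian form of degree $p$. It does not depend on the strength of the interaction, and it is neither Gaussian nor Tracy--Widom.
\end{abstract}

\section{Introduction}

\subsection{Model}

Let $W$ be an $N\times N$ GOE matrix with $\E W_{ij}^2=(1+\delta_{ij})/N$, and let $g_{i_1\dots i_p}$ be standard Gaussian variables, independent of each other and of $W$. Put $H_p(y)=\sum g_{i_1\dots i_p}y_{i_1}\cdots y_{i_p}$. We study the ground state energy
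\begin{equation}
G_N=\max_{|\sigma|^2=N}\Big\{\tfrac12\langle\sigma,W\sigma\rangle+\gamma N^{-(p-1)/2}H_p(\sigma)\Big\},
\qquad 0<\gamma^2\le\frac1{p(p-1)},
\end{equation}
for even $p>6$. The Hamiltonian has covariance $N\xi_\gamma(\sigma\cdot\sigma'/N)$ with $\xi_\gamma(q)=q^2/2+\gamma^2q^p$. The function $(\xi_\gamma'')^{-1/2}$ is strictly concave on $[0,1]$. Hence the model has full replica symmetry breaking, and $G_N/N\to\int_0^1\sqrt{\xi_\gamma''}$; see \cite{CS}.

For $\gamma=0$ we have the spherical Sherrington--Kirkpatrick (SK) model, whose low temperature fluctuations are those of the top eigenvalue of $W$. It is natural to ask what takes the place of that eigenvalue once replica symmetry is broken. We list what is known, giving the distribution and the order of the fluctuations of the ground state energy or of the log partition function.

\subsubsection*{Spherical models.}
\begin{enumerate}[(1)]
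\item Pure $2$-spin model at low temperature, also with a subcritical Curie--Weiss term: Tracy--Widom, $N^{1/3}$ \cite{BL1,BL2}.
\item Pure $p$-spin model, $p\ge3$, at zero temperature: Gumbel, order one \cite{SZ}.
\item Mixed even models in an external field, at zero temperature: Gaussian, $N^{1/2}$ \cite{CS}.
\end{enumerate}

\subsubsection*{The Ising SK model without field.}
\begin{enumerate}
\item[(4)] At the critical temperature: Gaussian, $(\log N)^{1/2}$ \cite{DH}.
\item[(5)] Below it, the order $N^{1/6}$ was predicted in the physics literature; see \cite{PR}. Polynomial upper and lower bounds were proved in \cite{AL}, and the exponent in \cite{O2}. In \cite{O1} the standardized free energy is shown to converge in law. The limit is characterized there through moments of finite SK systems and is not otherwise identified.
\end{enumerate}
To our knowledge, the limiting distribution has not been identified for any zero-field model in a phase with full replica symmetry breaking. This paper does so for a family of such models.

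\subsection{Definitions}

\begin{defn}[Airy problem]
Let $a_1>a_2>\cdots$ be the $\mathrm{Airy}_1$ point process, that is, the limit of $N^{2/3}(\lambda_i(W)-2)$ \cite{RRV}. Take it independent of the infinite array $g$. For $\theta>0$ set
\begin{equation}
M_{k,\theta}=\max_{u\in\R^k,\ |u|^2=\theta}\Big\{\frac12\sum_{i\le k}a_iu_i^2+H_p(u)\Big\}
-\frac{p\theta^{p-1}}2\sum_{i\le k}\Big(\frac{3\pi i}2\Big)^{-2/3}.
\end{equation}
\end{defn}

\begin{defn}[Rescaled model]
Let $n=N^{1/3}$ and $H(y)=\frac12N^{2/3}\langle y,Wy\rangle+H_p(y)$. Its covariance is $\xi(y\cdot y')$, where $\xi(r)=nr^2/2+\xi_p(r)$ and $\xi_p(r)=r^p$. Set
\[
G(\theta)=\max_{|y|^2=\theta}H(y),\qquad
\Gamma_N(s,\theta)=\frac1s\log\E e^{s(G(\theta)-\E G(\theta))},\qquad
\theta_N=(\gamma^2n)^{1/(p-2)}.
\]
\end{defn}
By homogeneity, $G_N=(n/\theta_N)G(\theta_N)$. The assumption on $\gamma$ says that $\xi_p''(\theta_N)\le n$.

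\subsection{Results}

\begin{thm}\label{thm:main}
There is $p_0$ such that the following holds for every even $p\ge p_0$.
\begin{enumerate}[(i)]
\item (Limiting distribution) The limit $M_\theta=\lim_{k\to\infty}M_{k,\theta}$ exists in probability and is integrable for large $\theta$. As $\theta\to\infty$, $M_\theta-\E M_\theta$ converges in distribution to a random variable $X_p$.
\item (Limit theorem) For every $0<\gamma^2\le1/(p(p-1))$, as $N\to\infty$,
\begin{equation}
\gamma^{\frac2{p-2}}\,N^{-\frac{p-3}{3(p-2)}}\,(G_N-\E G_N)\Rightarrow X_p,
\end{equation}
and all moments converge.
\item (Upper tail) For large $s$ we have $\log\E e^{sX_p}\asymp s^{3(p-2)/(p-3)}$.
\end{enumerate}
\end{thm}

The exponent in (iii) is $2$ for a Gaussian variable and $3$ for a Tracy--Widom variable. Thus $X_p$ is nondegenerate and is of neither type, and different values of $p$ give different types. The theorem follows from two reductions. The first says that the fluctuations are already decided on a sphere of bounded radius. The second says that, on such a sphere, they are decided by boundedly many eigenvectors of $W$.

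\begin{thm}\label{thm:red}
Let $p\ge p_0$ be even.
\begin{enumerate}[(i)]
\item (Radius) Let $\theta_*$ be large, depending on $p$, and put $L_*=\theta_*^p$ and $s_*=2^{-7}L_*^{0.145}$. For $0<s\le s_*$ and $\theta_*\le\theta\le\theta'\le\theta_N$,
\[
|\Gamma_N(s,\theta)-\Gamma_N(s,\theta')|\le L_*^{1/4}\,\theta_*/\theta .
\]
Moreover $\Gamma_N(s_*,\theta_*)\asymp s_*^{(2p-3)/(p-3)}$, uniformly in $N$ and $\theta_*$.
\item (Dimension) For fixed $\theta>0$ the limit $M_\theta$ exists, and $G(\theta)-c_N(\theta)\Rightarrow M_\theta$ for some constants $c_N(\theta)$.
\end{enumerate}
\end{thm}

\subsection{Method}

For part (i) we replace a small part of the disorder by a hierarchical field, as in Guerra's interpolation \cite{Gu}. We then change the radius and remove the field again. The errors made on this path are large. We show that they are nearly the same with and without the tilt $e^{sG}$, so that they cancel in $\Gamma_N$.

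The comparison of a tilted and an untilted pressure along a path of covariances is the strategy of \cite{O1,O2}, where the system size is varied. The pinned Brascamp--Lieb inequality (Lemma \ref{lem:BL}), the optimized interpolation in Section \ref{sec:apriori}, and the use of Chen's convexity theorem come from Aronow and Lopatto \cite{AL}. We reprove what we need for the sphere. The inequality \eqref{eq:ricc} is standard in stochastic localization \cite{El} and is a simple form of the projection estimate of \cite{O2}. The martingale in Section \ref{sec:apriori} is a version of Hessian ascent \cite{Su,JSS}. The new ingredients are the identity for the radial derivative (Section \ref{sec:radius}) and the reduction to the Airy problem (Section \ref{sec:dim}).

\subsection{Other regimes}

We treat only the ground state, and only large $p$. The constant $p_0$ absorbs crude polynomial losses and has not been optimized. We expect the theorem to hold for every $p\ge4$, and we conjecture that $X_4$ is, up to scale, the limit of \cite{O1} for the Ising model at all low temperatures. Neither statement is proved here.

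\subsection{Organization}

Section \ref{sec:main} deduces Theorem \ref{thm:main} from Theorem \ref{thm:red}. Section \ref{sec:tools} introduces hierarchical fields, and Section \ref{sec:apriori} contains a priori bounds. The two parts of Theorem \ref{thm:red} are proved in Sections \ref{sec:flow} and \ref{sec:dim}. The eigenvalue estimates that we use are in Section \ref{sec:eig}.

\begin{nrem}
Constants $c,C$, and those in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $p$. In Sections \ref{sec:apriori} and \ref{sec:flow} the radius $\theta$ is large and $L\asymp\theta^p$. We write $A\lp B$ if $A\lesssim\theta^{D}B$ for an absolute exponent $D$, \emph{not depending on $p$}. For example $\log L\lp1$, $L\lp n$, and $\theta^{p-j}\lp L\lp\theta^{p-j}$ for $j\le5$. We choose $p_0\ge1000$ so large that the factor $\theta^D$ is always at most $L^{0.0005}$. The symbol $o(1)$ stands for $O(N^{-5})$ in these sections.
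\end{nrem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We use the following theorem of Chen \cite{Ch}. If $F$ is a convex Lipschitz function of a Gaussian vector, then $s\mapsto s^{-1}\log\E e^{sF}$, with value $\E F$ at $0$, is convex on $\R$. In particular
\[
\log\E e^{-s(G(\theta)-\E G(\theta))}\le s\Gamma_N(s,\theta)\qquad(s>0).
\]

Fix $s>0$ and choose $\theta_*$ with $s_*\ge2s$. Since $\Gamma_N$ increases in its first argument, Theorem \ref{thm:red} (i) bounds $\E e^{2s|G(\theta)-\E G(\theta)|}$ uniformly in $N$ and $\theta\in[\theta_*,\theta_N]$. For fixed $\theta\ge\theta_*$, part (ii) and uniform integrability then give $G(\theta)-\E G(\theta)\Rightarrow M_\theta-\E M_\theta$. They also give
\[
\Gamma_N(s,\theta)\to\Gamma_\infty(s,\theta):=s^{-1}\log\E e^{s(M_\theta-\E M_\theta)}.
\]
By part (i), $\Gamma_\infty(s,\theta)$ is Cauchy as $\theta\to\infty$, and its limit $\Gamma_\infty(s)$ is also the limit of $\Gamma_N(s,\theta_N)$.

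The families $M_\theta-\E M_\theta$ and $G(\theta_N)-\E G(\theta_N)$ therefore have eventually bounded exponential moments of every order. Every subsequential limit of either family has moment generating function $e^{s\Gamma_\infty(s)}$ for $s>0$. This proves (i) and (ii). For (iii), given a large $s$, choose $\theta_*$ with $s_*=s$. Then $L_*^{1/4}\ll s^2$, so $\Gamma_\infty(s)\asymp s^{(2p-3)/(p-3)}$. \qed

\section{Hierarchical fields}\label{sec:tools}

Fix $1\le\theta\le\theta_N$ and $\beta=N^{100}$. In this section $H$ has covariance $\kappa(y\cdot y')$, where $\kappa$ is a nonnegative combination of $r^2$ and $r^p$. Let $s\ge0$, and let $\zeta:[0,T]\to[s,\beta]$ be nondecreasing. We call $\zeta_\tau$ the \emph{mass} at time $\tau$. Define $\Phi$ on $[0,T]\times\R^N$ by
\[
\partial_\tau\Phi+\tfrac12(\Delta\Phi+\zeta_\tau|\nabla\Phi|^2)=0,\qquad
\Phi(T,Y)=\frac1\beta\log\int_{|y|^2=\theta}e^{\beta(H(y)+Y\cdot y)}\,\dd y,
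\]
where $\dd y$ is the uniform probability measure. Put
\[
F=\Phi(0,0),\qquad\Lambda_s=s^{-1}\log\E e^{sF},\qquad\Lambda_0=\E F,\qquad\Gamma(s)=\Lambda_s-\Lambda_0 .
\]
A polynomial of degree $p$ on the unit sphere has Lipschitz constant at most $p$ times its supremum. Hence replacing $\Phi(T,Y)$ by $\max_y(H(y)+Y\cdot y)$ changes $\Lambda_s$ by $o(1)$ for $s\le N$. In particular $\Gamma(s)=\Gamma_N(s,\theta)+o(1)$ when $\kappa=\xi$ and $T=0$.

Under the law $\p_s$, the distribution of $H$ is tilted by $e^{sF}$. The field $Y$ solves $\dd Y=\zeta\nabla\Phi\,\dd\tau+\dd B$ with $Y_0=0$ and $B$ a Brownian motion. Finally $y$ is drawn from the Gibbs measure in the field $Y_T$.

For $v\in[s,\beta]$ let $h(v)=|\{\tau:\zeta_\tau\le v\}|$, and let $\caF_v$ be generated by $H$ and $(Y_\tau)_{\tau\le h(v)}$. Let $\yb_v$ and $C_v$ be the conditional mean and covariance of $y$ given $\caF_v$, and let $A_v=\nabla^2\Phi(h(v),Y_{h(v)})$. We also index these objects by time. Let $y^v$ be a conditionally independent copy of $y$ given $\caF_v$, and set
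\[
R_v=y\cdot y^v,\qquad S_v=\E R_v=\E|\yb_v|^2,\qquad V_v=\var R_v,\qquad\omega_v=\E\Tr A_vC_v .
\]
Both $S_v$ and $\E R_v^p$ are nondecreasing, being second moments of martingales.

The facts below are standard; see \cite[Section 2]{AL} and \cite[Section 2]{O2}. They are derived for step functions $\zeta$, when only finitely many Gaussian variables are involved, and extend by continuity at fixed $N$. It\^o's formula gives $\dd\yb=A\,\dd B$ and $\dd A=-\zeta A^2\dd\tau+\dd(\text{martingale})$. Therefore
\begin{equation}\label{eq:AC}
\dd S=\E\Tr A^2\,\dd\tau,\qquad A_v=vC_v+\int_v^\beta\E[C_u|\caF_v]\,\dd u,\qquad
v\,\E\Tr C_v^2\le\omega_v\le v^{-1}\E\Tr A_v^2 .
\end{equation}
With $\varrho(v)=vh'(v)$ this gives
\begin{equation}\label{eq:stiff}
\omega_v\,\dd v\le\dd S_v/\varrho(v).
\end{equation}
Fix a time $\sigma$ and a unit vector $e$ that is known at that time. The conditional mean $a(\tau)$ of $\langle e,A_\tau e\rangle$ satisfies $a'\le-\zeta a^2$. Hence
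\begin{equation}\label{eq:ricc}
\big\|\E[A_\tau\,|\,\text{past up to time }\sigma]\big\|\le\Big(\int_\sigma^\tau\zeta\Big)^{-1}.
\end{equation}

The tilts telescope. Relative to the Gaussian measure and $\dd y$, the law $\p_s$ has density proportional to
\begin{equation}\label{eq:pinned}
\exp\Big(\beta\big(H(y)+Y_T\cdot y\big)-\int_s^\beta\Phi_v\,\dd v\Big),\qquad\Phi_v=\Phi(h(v),Y_{h(v)}).
\end{equation}
Suppose that a standard Gaussian coordinate $\mathsf g$ enters the energy through the term $\mathsf g\,\phi(y)$ and is revealed at mass $v$. (The coordinates of $H$ are revealed at mass $s$.) Integration by parts in \eqref{eq:pinned} gives
\begin{equation}\label{eq:ibp}
\E[\mathsf gf]=\E\,\partial_{\mathsf g}f+\E\Big[f\Big(\beta\phi(y)-\int_v^\beta\phi(y^u)\,\dd u\Big)\Big].
\end{equation}
If $\kappa$ and $h$ depend on a parameter, and a dot denotes the derivative in it, then
\begin{equation}\label{eq:der}
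2\dot\Lambda_s=\beta\big(\dot\kappa(\theta)+\dot h(\beta)\theta\big)-\int_s^\beta\E\big[\dot\kappa(R_v)+\dot h(v)R_v\big]\dd v .
\end{equation}

\begin{lem}\label{lem:BL}
Let $L_v=y\cdot\yb_v-|\yb_v|^2/2$, so that $\E L_v=S_v/2$.
\begin{enumerate}[(a)]
\item Let $X$ be invariant under simultaneous rotations of $(H,Y,y)$. Suppose that, for fixed $y$, it is affine in the Gaussian coordinates with gradient of norm at most $\sigma$. Then $X$ has variance at most $\sigma^2$ and sub-Gaussian tails on the scale $\sigma$.
\item For deterministic $k$ we have $\var\int k_vL_v\,\dd v\le\int k_v^2\omega_v\,\dd v$.
\item Suppose that $\zeta\ge2s$ and that $X$ has variance at most $\sigma_{s'}^2$ under $\p_{s'}$. Then
\[
|\E_sX-\E_0X|\le\big(2s\Gamma(2s)\big)^{1/2}\Big(\frac1s\int_0^s\sigma_{s'}^2\,\dd s'\Big)^{1/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Condition on $y$. Each $\Phi_v$ is convex in the Gaussian coordinates. By \eqref{eq:pinned}, the conditional law is log-concave, and its potential has Hessian $Q=I+\int Q_v\,\dd v$, where $Q_v\ge0$ is the Hessian of $\Phi_v$. By rotation invariance, conditional means of invariant quantities do not depend on $y$. This proves (a).

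For (b), note that $\Phi_v$ is jointly convex in the Gaussian coordinates and in an additional linear field. The gradient of $L_v$ is the mixed Hessian applied to $y-\yb_v$. So for every direction $e$,
\[
(e\cdot\nabla L_v)^2\le\langle e,Q_ve\rangle\,\langle y-\yb_v,A_v(y-\yb_v)\rangle .
\]
By Cauchy--Schwarz in $v$, the function $X=\int kL$ satisfies
\[
\langle\nabla X,Q^{-1}\nabla X\rangle\le\int k_v^2\langle y-\yb_v,A_v(y-\yb_v)\rangle\,\dd v .
\]
Now apply the Brascamp--Lieb inequality $\var X\le\E\langle\nabla X,Q^{-1}\nabla X\rangle$ \cite{BrL}.

For (c), we have $\partial_{s'}\E_{s'}X=\cov_{s'}(F,X)$. Also $\int_0^s\var_{s'}F\,\dd s'=\E_sF-\E_0F\le2\Gamma(2s)$, by convexity of $s\Lambda_s$. Apply Cauchy--Schwarz.
\end{proof}

\begin{lem}\label{lem:point}
Let $I_-\subset[s,u]$ and $I_+\subset[u,\beta]$ be intervals. Let $\ell$ be the oscillation of $S$ on $I_-\cup\{u\}\cup I_+$. Then
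\[
V_u\lesssim\ell^2+\frac{\omega_u}u+\sum_\pm\frac1{|I_\pm|^2}\int_{I_\pm}\omega .
\]
The interval $I_+$ may be omitted if $\ell$ is replaced by $\theta-\inf_{I_-}S$.
\end{lem}

\begin{proof}
Let $L_\pm$ be the average of $L_v$ over $I_\pm$. If $I_+$ is omitted, let $L_+=\theta/2$. We have
\[
V_u=\var|\yb_u|^2+2\E\langle\yb_u,C_u\yb_u\rangle+\E\Tr C_u^2 .
\]
The last term is bounded by \eqref{eq:AC}. The first is bounded by Lemma \ref{lem:BL} (b), because
\[
2\E[L_-|\caF_u]\le|\yb_u|^2\le2\E[L_+|\caF_u]
\]
and the means of the three terms differ by at most $\ell$.

For the middle term, let $z$ be the average of $\yb_v$ over $I_-$. Then $\langle z,C_uz\rangle=\var(L_-|\caF_u)$, and $|\yb_u-z|^2\le2\E[L_+-L_-|\caF_u]$. It remains to use
\[
2\,\E\langle\yb_u-z,C_u(\yb_u-z)\rangle\le\E\Tr C_u^2+\E|\yb_u-z|^4.\qedhere
\]
\end{proof}

\section{A priori bounds}\label{sec:apriori}

Put
\[
u_*(r)=\sqrt{N\xi''(r)},\qquad\caP=\int_0^\theta u_*,\qquad
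x(r)=\frac{u_*'(r)}{\xi''(r)}=\frac{\xi_p'''(r)}{2(1+\xi_p''(r)/n)^{3/2}} .
\]
On $[0,\theta_N]$ we have $\xi''\asymp n$, $u_*\asymp n^2$, $x\asymp r^{p-3}$, $x'\asymp r^{p-4}$ and $|x''|\lesssim r^{p-5}$.

Let $\psi$ be such that $\psi$ and $\xi-\psi$ are nonnegative combinations of $r^2$ and $r^p$. Let $q:[0,\beta]\to[0,\theta]$ be nondecreasing. Take $\kappa=\xi-\psi$ and $h=\psi'\circ q$, and write $\zeta(r)$ for the mass at time $\psi'(r)$. Define $\caB_\psi(R,q)=\psi(R)-\psi(q)-\psi'(q)(R-q)\ge0$ and
\[
\Psi_s(\psi,q)=\Lambda_s+\frac\beta2\caB_\psi(\theta,q(\beta))-\frac12\int_0^{q(\beta)}\zeta(r)\,r\psi''(r)\,\dd r .
\]
The middle term amounts to continuing the field at mass $\beta$ up to $r=\theta$. Formula \eqref{eq:der} gives Guerra's identity
\begin{equation}\label{eq:guerra}
\frac{\dd}{\dd\lambda}\Psi_s(\psi+\lambda\psi_1,q)=\frac12\int_s^\beta\E\,\caB_{\psi_1}(R_v,q(v))\,\dd v\ge0 .
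\end{equation}
We write $\Lambda_s^\circ=\Psi_s(0,q)$ for the value without field.

\begin{lem}\label{lem:upper}
Suppose that $\theta-q(\beta)\le N^{-110}$, and that $u\asymp n^2$ solves $u'=\zeta\xi''$ on $[0,q(\beta)]$. Then
\[
\Lambda_s^\circ\le\Psi_s(\psi,q)\le\caP+\frac12\int_0^{q(\beta)}\frac{(u-u_*)^2}u\,\dd r+o(1).
\]
\end{lem}

\begin{proof}
By \eqref{eq:guerra} we may take $\psi=\xi$. Let $z=u(q(\beta))$. Then $\Phi(T,Y)\le|Y|^2/(2z)+z\theta/2$. Solving the equation with this terminal value gives $\Lambda_s\le z\theta/2+\frac12\int N\xi''/u$. Finally, $z\,q(\beta)-\int\zeta r\xi''=\int u$.
\end{proof}

\begin{prop}\label{prop:apriori}
Let $1\le s\le L^{1/6}$ and $K=s^{1/(p-3)}$. Then
\[
\Lambda^\circ_s-\caP\lesssim K^{2p-3},\qquad \caP+cK^{2p-3}-\Lambda^\circ_s\lp(L/s)^{1/3},\qquad -o(1)\le\caP-\Lambda^\circ_0\lp L^{2/7}.
\]
\end{prop}

\begin{proof}
For the first bound use Lemma \ref{lem:upper} with $\zeta=\max(x,s)$ and with $u=u_*$ where $x\ge s$. Then $|u-u_*|\lesssim nsK$ on an interval of length $O(K)$. Taking $\zeta=x$ gives $\Lambda_0^\circ\le\caP+o(1)$. The last bound follows from the first two with $s=L^{1/7}$, since $\Lambda^\circ_0\ge2\Lambda^\circ_s-\Lambda^\circ_{2s}$ by Chen's theorem.

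It remains to prove the second bound. Put $b=\xi_p''(\theta)/2\le n/2$ and $\psi=\xi_p+br^2/2$, so that $\psi''\asymp b$ on $[-\theta,\theta]$.

\emph{Step 1: optimized interpolation.} Let $U(\lambda)$ be the minimum of $\Psi_s(\lambda\psi,\cdot)$ over nondecreasing $\zeta:[0,\theta]\to[s,\beta]$. Write $S(r)$ for the value of $S$ at time $\lambda\psi'(r)$. The first variation is $\frac\lambda2\int\delta\zeta\,(S(r)-r)\psi''\,\dd r$. So at a minimizer the measure $\dd\zeta$, with $\zeta(0-)=s$ and $\zeta(\theta+)=\beta$, is carried by the minimum points of
\[
r\mapsto\int_r^\theta(S(r')-r')\psi''(r')\,\dd r'.
\]
The point $\theta$ is not a minimum point, because $S<\theta$. At all minimum points $S(r)=r$ and $S'(r)\le1$. (At $r=0$ we use $S(0)=0$, which holds because $p$ is even.) By \eqref{eq:AC}, we get $S_v=q(v)$ and $\omega_v\le1/(\lambda bv)$ for almost every $v$.

Cut $[v,2v]$ into at most $\theta/\delta+1$ intervals on each of which $S$ varies by at most $\delta$. Apply Lemma \ref{lem:point} with $I_\pm$ reaching the ends of these intervals, and use $V\le\theta^2$ near the ends. With $\delta=(\lambda bv^2)^{-1/3}$ we obtain
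\[
\int_v^{2v}V\lp v\delta^2+\frac{\log(2+bv^2)}{\delta\lambda bv}\lp\frac{\log(2+bv^2)}{(\lambda b)^{2/3}v^{1/3}} .
\]
(If $\delta>1$, the last bound is trivial.) The function $U$ is Lipschitz, and $U'\lesssim b\int_s^\beta V$ by \eqref{eq:guerra}. Summing over dyadic $v\ge s$ and integrating in $\lambda$ gives $U(1)-\Lambda^\circ_s\lp(L/s)^{1/3}$.

\emph{Step 2: a lower bound for $U(1)$.} Now $H(y)=\frac12\langle y,W_0y\rangle$, where $W_0$ is a GOE matrix with off-diagonal variance $n_0=n-b$. Let $f(0)=0$, $f(\theta)=\theta$ and $|f'-1|\le\frac12$, and put $a=\psi''/f'$. Consider a martingale with
\[
\dd\sigma=a^{-1/2}\Sigma^{1/2}\dd B,\qquad\Sigma\ge0,\qquad\Tr\Sigma=1,\qquad\Sigma\sigma=0 .
\]
It satisfies $|\sigma|^2=f(r)$ at time $\psi'(r)$. (Approximation by Euler schemes suffices for what follows.) Apply It\^o's formula to $\Phi(\tau,B_\tau+\int_0^\tau\zeta\sigma)$, and bound the terminal value from below at $y=\sigma$. This gives
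\[
\Psi_s\ge\frac12\int_0^\theta\Big(f'\,\E\big[\Tr W_0\Sigma+2\sqrt a\Tr\Sigma^{1/2}\big]+\zeta(f-r)\psi''\Big)\dd r-o(1).
\]

Let $W_1$ be the compression of $W_0$ to a hyperplane orthogonal to $\sigma$. Choose $\Sigma=a(z-W_1)^{-2}$ on this hyperplane, with $z>\lambda_1(W_1)$ such that $\Tr\Sigma=1$. The bracket then equals $z+a\Tr(z-W_1)^{-1}$. This is at least $\E\max_{|e|=1}[\langle e,W_1e\rangle+2\sqrt a\,\mathsf g\cdot e]$, for a standard Gaussian vector $\mathsf g$. By the Sudakov--Fernique inequality and interlacing, the latter is at least the mean of $\lambda_2(W_0+\sqrt aW')$ over an independent GOE matrix $W'$ of variance one. Lemma \ref{lem:eig} (a) now gives
\[
\Psi_s\ge\int_0^\theta\Big(\sqrt{N(n_0f'^2+\psi''f')}+\frac12\zeta(f-r)\psi''\Big)\dd r-C\theta .
\]
Put $f=r+\phi$, expand to second order in $\phi'$, and integrate the linear term by parts. We find
\[
\Psi_s\ge\caP-C\theta+\frac12\int(\zeta-x)\phi\,\psi''\,\dd r-Cb^2\int\phi'^2\dd r .
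\]
On an interval $[0,cK]$ we have $\zeta-x\ge s/2$. Take for $\phi$ a tent function on this interval, of height $c'sK^2/b$ with $c'$ small. The last two terms then contribute at least $c''s^2K^3=c''K^{2p-3}$.
\end{proof}

\section{Proof of Theorem \ref{thm:red} (i)}\label{sec:flow}

\subsection{The order parameter}

Fix a large $\theta_0$ and let $\theta\in[\theta_0,2\theta_0]$ with $\theta\le\theta_N$. Put
\[
L=\theta_0^p,\quad B=L^{0.29},\quad\eta_0=L^{-0.31},\quad\varepsilon=L^{-0.01},\quad w=L^{-7/15},\quad\caR_0=L^{-0.4}.
\]
These satisfy $\eta_0B=\varepsilon^2$ and $\caR_0=Lw^3=B/(\eta_0L)$. Let
\[
m=x(\theta-w),\qquad\mu=\tfrac12w\,x'(\theta-w),\qquad t=\frac{v-m}\mu,\qquad e(v)=\min\{1,(v_2/v)^{3/4}\}.
\]
Here $v_2\asymp\theta_0^{p-3}$ does not depend on $\theta$ and satisfies $v_2\ge2m$. Fix $v_0\in[1,L^{0.145}]$ and define
\begin{equation}\label{eq:q}
q(v)=\begin{cases}0,&v\le v_0,\\ x^{-1}(v),&v_0<v\le m,\\ \theta-w\,e(v)(1+t)^{-1/2},&v>m .\end{cases}
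\end{equation}

We consider the family of models in which $\theta$ is as above and $\psi$ has one of the two forms
\[
\lambda\big(\varepsilon r^2/2+\eta_1r^p\big),\quad0\le\lambda\le1;\qquad\qquad\varepsilon r^2/2+\eta r^p,\quad\eta_1\le\eta\le2\eta_0 .
\]
Here $\eta_1=\varepsilon/L$. For $s\le v_0$ we have $\Gamma(s)=\Psi_s-\Psi_0$. Let $\Gamma^*(s)$ be the supremum of $\Gamma(s)$ over the family.

Apply Lemma \ref{lem:upper} with $u=u_*$ on $[x^{-1}(v_0),\theta-w]$. Below this interval $|u-u_*|\lp nv_0$. Above it $|u-u_*|\lp n(L\caR_0)^{1/2}$, on an interval of length $w$. Together with Proposition \ref{prop:apriori} this gives
\begin{equation}\label{eq:B}
|\Psi_s-\caP|\lp B,\qquad|\Lambda^\circ_s-\caP|\lp B,\qquad\Gamma^*(s)\lp B\qquad(s\le v_0).
\end{equation}

\begin{prop}\label{prop:osc}
Let $0<s\le v_0/2$ and $\Xi=(s\Gamma^*(2s))^{1/2}$. The oscillation of $\Gamma(s)$ over the family is $\lp\varepsilon^{1/2}(v_0+\Xi)$.
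\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:red} (i)]
Take $v_0=L_*^{0.145}$ for all $\theta_0=2^i\theta_*$. By Proposition \ref{prop:osc}, the oscillation of $\Gamma(s)$ in the range belonging to $\theta_0$ is $O(L^{-0.004}(v_0+\Xi))$. By \eqref{eq:B}, $\Gamma^*(s)\lesssim L^{0.3}$. Consecutive ranges share a model without field. Induction on $j\le7$, summing the oscillations over $i$, therefore gives
\[
\Gamma^*(s)\lesssim L_*^{0.3}(L/L_*)^{0.3\cdot2^{-j}}\qquad(s\le2^{-j}v_0).
\]
For $s\le s_*$ the oscillation is then $O(L_*^{0.23}(L/L_*)^{-0.001})$. Summing over $i$ proves the first claim. The second follows from Proposition \ref{prop:apriori}, because $s_*^2\asymp L_*^{0.29}$ dominates $L_*^{2/7}$ and $(L_*/s_*)^{1/3}$ by a power of $L_*$.
\end{proof}

The rest of this section proves Proposition \ref{prop:osc}. Superscripts indicate the tilt. For models of the second form put
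\[
B_\eta^{s'}=\eta\int_{s'}^\beta\E\,\caB_{\xi_p}(R_v,q(v))\,\dd v,\qquad
\rho=1+\frac1B\Big(B_\eta^0+B_\eta^s+\frac1s\int_0^sB_\eta^{s'}\dd s'\Big).
\]
By \eqref{eq:guerra} and \eqref{eq:B}, for each $\theta$,
\begin{equation}\label{eq:rho}
\int_{\eta_1}^{2\eta_0}\rho\,\frac{\dd\eta}\eta\lp1 .
\end{equation}
So an error term that is at most linear in $\rho$ may be estimated as if $\rho=1$. Since $p$ is even, we have
\begin{equation}\label{eq:conv}
\caB_{\xi_p}(R,q)\asymp(|R|+q)^{p-2}(R-q)^2 .
\end{equation}
Write $c_\psi=\psi''(\theta)$ and $c_v=\varepsilon+\eta v$. Then $c_\psi\lp\eta L\lp c_\psi$. From \eqref{eq:q},
\begin{equation}\label{eq:varrho}
\varrho(v)\gp c_v\quad(v_0<v\le m),\qquad
\varrho(v)\gp c_\psi\,\frac{v\,e(v)}L\,(1+t)^{-3/2}\quad(v>m).
\end{equation}

\subsection{Estimates above the mass $m$}

Put $d_v=\theta-S_v$ and
\[
\rho_{s'}=1+\caR_0^{-1}\int_{m/2}^\beta\E_{s'}(R_v-q(v))^2\,\dd v .
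\]
By \eqref{eq:conv}, each of $\rho_0$, $\rho_s$ and the average of $\rho_{s'}$ over $[0,s]$ is $\lp\rho\,\eta_0/\eta$.

\begin{lem}\label{lem:top}
For $s',s''\le v_0$, with all integrals over $v\in[m,\beta]$,
\begin{gather*}
\int\big(\E_{s'}(\theta-R_v)^2+(\theta-q)^2\big)\lp\rho_{s'}\caR_0,\qquad
\int V^{s'}_v\lp\rho_{s'}^{3/4}\Big(\frac{\caR_0}{c_\psi L}\Big)^{1/2},\\
\int(d_v^{s''}+\theta-q)^2\,\omega^{s'}_v\lp\rho_{s''}\,\rho_{s'}^{1/2}\,\frac{\caR_0}{c_\psi L}.
\end{gather*}
\end{lem}

\begin{proof}
The first bound, also with lower limit $m-2\mu$, follows from $\int_{m-2\mu}^\beta(\theta-q)^2\lp\mu w^2\lp\caR_0$.

Split $[m,\beta]$ into shells on which $1+t\in[2^j,2^{j+1}]$. The $j$th shell has length $l=2^j\mu$; enlarge it by $l/2$ on each side. Since $d_v$ decreases, the first bound shows that on the enlarged shell $d_v\le\ell$, where $\ell$ is a constant times a power of $\theta$ times $(\rho_{s'}\caR_0/l)^{1/2}$. Also $\theta-q\lp(\caR_0/l)^{1/2}$ there. By \eqref{eq:varrho} we have $\varrho\gp c_\psi ve(v)\caR_0^{1/2}l^{-3/2}$, and by \eqref{eq:stiff} we have $\int\omega\le\ell/\inf\varrho=:\Omega$. So the shell contributes $\lp\rho_{s''}\rho_{s'}^{1/2}\caR_0/(c_\psi ve(v))$ to the third integral.

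For the second integral apply Lemma \ref{lem:point} with $|I_\pm|=l'\le l/2$, omitting $I_+$ near $\beta$. The squared oscillations integrate to $O(l'\ell^2)$, so the shell contributes $O(\Omega/l'+l'\ell^2)$. Optimizing in $l'$ gives
\[
\Omega^{1/2}\ell+\frac\Omega l\lp\rho_{s'}^{3/4}\Big(\frac{\caR_0}{c_\psi ve(v)}\Big)^{1/2}+\frac{\rho_{s'}^{1/2}}{c_\psi ve(v)} .
\]
The first term dominates, because $c_\psi L\caR_0\gp1$. There are $O(\log L)$ shells below $v_2$, and $ve(v)\gp L^{3/4}v^{1/4}$, so the sums over shells converge.
\end{proof}

\subsection{Inserting the field}\label{sec:insert}

We show that, for fixed $\theta$, the oscillation of $\Gamma(s)$ over all $\psi$ is $\lp\varepsilon^{1/2}(v_0+\Xi)$.

For models of the first form, a change of $\lambda$ rescales the field and the two parts $H^{(2)}$, $H^{(p)}$ of $H$. Thus $\partial_\lambda\Lambda_s$ is the mean of
\[
\frac{Y_T\cdot y}{2\lambda}-\frac{\varepsilon H^{(2)}(y)}{2(n-\lambda\varepsilon)}-\frac{\eta_1H^{(p)}(y)}{2(1-\lambda\eta_1)} .
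\]
By Lemma \ref{lem:BL} (a), its variance is $\lp\varepsilon/\lambda$. By part (c), $\Gamma(s)$ changes by $\lp\varepsilon^{1/2}\Xi$ in total.

For models of the second form, $2\eta\,\partial_\eta\Gamma(s)=B_\eta^s-B_\eta^0$. In view of \eqref{eq:rho}, it is enough to prove
\begin{equation}\label{eq:goal}
|B_\eta^s-B_\eta^0|\lp\rho\,\varepsilon^{1/2}(v_0+\Xi).
\end{equation}
We split the integrand as
\[
\eta\,\E\caB_{\xi_p}(R_v,q)=\eta\,\E\caB_{\xi_p}(R_v,S_v)+\eta\,\caB_{\xi_p}(S_v,q).
\]
The first term is the \emph{variance part}, which we show to be small for both tilts. The second is the \emph{mean part}. The difference of the two mean parts is $\int k_v(S_v^s-S_v^0)\,\dd v$, where $k$ is deterministic and
\[
|k_v|\lesssim\eta\,(S_v^s+S_v^0+q)^{p-2}\big(|S_v^s-q|+|S_v^0-q|\big).
\]
By Lemma \ref{lem:BL} (b), (c), this difference is at most $C\Xi$ times the square root of the average of $\int k^2\omega^{s'}$ over $s'\in[0,s]$.

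\subsubsection{Masses above $m$}
By Lemma \ref{lem:top}, the variance part and this square root are both
\[
\lp c_\psi\,(\rho\,\eta_0/\eta)^{3/4}\big(\caR_0/(c_\psi L)\big)^{1/2}\lp\rho^{3/4}L^{-0.17}.
\]
Here we used $c_\psi\gp\varepsilon$.

\subsubsection{Small masses}
For $v\le m$ and both tilts we claim that
\begin{equation}\label{eq:weight}
\eta\,\E R_v^p\lp\eta v+\varepsilon\rho .
\end{equation}
Let $v'=\max(v,\varepsilon/\eta)$. If $v'>m/2$, use $|R_v|\le\theta$. Otherwise use the monotonicity of $\E R_v^p$, and average $R^p\lesssim\caB_{\xi_p}(R,q)+q^p$ over $[v',2v']$. This gives the bound $\eta v'+\rho B/v'$. The claim follows, since $B/v'\le B\eta/\varepsilon\le2\varepsilon$.

Let $v_1=8v_0+8\varepsilon^{-1/2}$. By \eqref{eq:weight}, the masses below $v_1$ contribute $\lp v_1\varepsilon\rho\lp\rho\,\varepsilon^{1/2}v_0$ to $B_\eta^s$ and to $B_\eta^0$.

\subsubsection{Masses between $v_1$ and $m$}
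There are $O(\log L)$ dyadic intervals $I=[v,2v]$ to consider; the last one is cut at $m$. On $[v/4,4v]$ we have $q'\lp1/v$. By \eqref{eq:conv},
\[
\caR:=\int_{v/4}^{4v}\E(R_u-q(u))^2\dd u\lp\frac{\rho B}{\eta v},\qquad\text{so that}\qquad
\eta v\,(\caR/v)^{1/2}\lp\varepsilon\rho^{1/2}.
\]

\emph{Mean part.} Suppose that $|S-q|=\delta$ at a point of $I$. By monotonicity, $|S-q|\ge\delta/2$ on an interval of length $\gp v\delta$. Hence $\delta^3\lp\caR/v$, and since $\delta\lp1$ we get $\delta^2\lp(\caR/v)^{1/2}$. By \eqref{eq:weight}, $|k|\lp\eta v\sup\delta+\varepsilon\rho$. By \eqref{eq:stiff} and \eqref{eq:varrho}, $\int_Ik^2\omega^{s'}\lp\sup k^2/c_v\lp\varepsilon\rho^2$, as required.

\emph{Variance part.} Apply Lemma \ref{lem:point} with $|I_\pm|=l=\varepsilon^{-1/2}$. This gives
\[
\int_IV\lp\frac1{c_vl}+\int_I(S_{u+l}-S_{u-l})^2\,\dd u .
\]
The last integral is $\lp l$. For a second bound, cut $I$ into blocks of length $\delta v\ge2l$. The increment of $S$ over a block is $\lp\delta$ plus the averages of $|S-q|$ over the neighbouring blocks. So the integral is $\lp l(\delta+\caR/(\delta v))$. Optimizing in $\delta$ gives $l((\caR/v)^{1/2}+l/v)$. The two bounds yield
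\begin{equation}\label{eq:VI}
(\eta v+\varepsilon\rho)\int_IV\lp\rho\,\varepsilon^{1/2}.
\end{equation}
This settles the masses $v\ge m/16$, where $\eta\caB_{\xi_p}(R,S)\lp\eta v(R-S)^2$.

For smaller masses we must control large values of $R_v$. In each dyadic interval $I_j$ up to $m/2$, choose a point $u_j$ at which $V$ is at most its average, and write $S_j=S_{u_j}$. Suppose $u_j\ge2v$, and let $y'=y^v$. Then
\[
R_v=\yb_{u_j}\cdot\yb'_{u_j}+(y-\yb_{u_j})\cdot y'+\yb_{u_j}\cdot(y'-\yb'_{u_j}).
\]
The two branches are independent given $\caF_v$. Use $C_u\le A_u/u$ and \eqref{eq:ricc} between the masses $u_j/2$ and $u_j$. The last two terms then have second moments $\lp1/(u_j^2c_{u_j})$. The first term is bounded in absolute value by the larger of $|\yb_{u_j}|^2$ and $|\yb'_{u_j}|^2$. Therefore
\[
\E(|R_v|-S_j)_+^2\lp V_{u_j}+1/(u_j^2c_{u_j}).
\]
Let $j_0$ be the first index with $u_{j_0}\ge2v$, and let $S_{j+1}=\theta$ for the last index $j$. By considering the largest $j$ with $2S_j\le|R|$, we see that
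\[
\caB_{\xi_p}(R,S_v)\lesssim S_{j_0}^{p-2}(R-S_v)^2+\sum_{j\ge j_0}S_{j+1}^{p-2}(|R|-S_j)_+^2 .
\]
By \eqref{eq:weight}, $\eta S_{j+1}^{p-2}\lp\eta u_j+\varepsilon\rho$. After integration in $v$, the variance part is
\[
\lp\sum_j(\eta u_j+\varepsilon\rho)\Big(\int_{I_j}V+\frac1{u_jc_{u_j}}\Big)\lp\rho\,\varepsilon^{1/2},
\]
by \eqref{eq:VI} and $u_j\ge\varepsilon^{-1/2}$. This proves \eqref{eq:goal}.

\subsection{Changing the radius}\label{sec:radius}

Let now $\eta\in[\eta_0,2\eta_0]$, so that $c_\psi$ is $L^{0.69}$ up to powers of $\theta$. We show that
\begin{equation}\label{eq:goal2}
\frac1{\eta_0}\iint|\partial_\theta\Gamma(s)|\,\dd\theta\,\dd\eta\lp L^{-0.02}(1+\Xi).
\end{equation}
Together with Section \ref{sec:insert}, this proves Proposition \ref{prop:osc}. The computation below is made for each of the tilts $s$ and $0$, and we write $s$ for either.

Let $K$ be the distribution function that vanishes below $m$, equals $1$ above $2m$, and is proportional to $1-(1+t)^{-3/2}$ in between. Differentiating \eqref{eq:q} gives $\partial_\theta q=0$ below $m$. Above $m$ it gives
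\[
\partial_\theta q=1-e(v)(1+t)^{-3/2}+O(\theta-q),\qquad\text{so that}\qquad|\partial_\theta q-K|\lp\theta-q .
\]
Put $f=\nabla H(y)+Y_T$ and $z=y\cdot f/\theta$. At fixed $h$ we have $\partial_\theta\Lambda_s=\E z/2$. Hence, by \eqref{eq:der},
\begin{equation}\label{eq:dtheta}
2\partial_\theta\Psi_s=\E z+\int_m^\beta(q-S_v)\,\psi''(q)\,\partial_\theta q\,\dd v+o(1).
\end{equation}
We will express $\E z$ through the overlaps, so that the linear terms in \eqref{eq:dtheta} cancel.

\subsubsection{An identity for $\E z$}

Define $\varphi$ by $\varphi(\tau)\dd\tau=\dd K(v)$ at $\tau=h(v)$. Then $\Delta^{-1}:=\int\varphi^2\dd\tau\lp1/(c_\psi w)\lp L^{-0.2}$. Put
\begin{gather*}
Z_u=\int_{\zeta_\tau\le u}\varphi\,(\dd Y_\tau-\zeta_\tau y\,\dd\tau),\qquad U_u=Z_u\cdot y,\qquad Z=Z_\beta,\qquad U=U_\beta,\\
J_v=\int_v^\beta d_u\,\dd u,\qquad J=\int J_v\,\dd K(v),\qquad\mathcal J(u)=\int_{v\le u}J_v\,\dd K(v),\qquad\mathcal M(u)=\int_{v\le u}v\,\dd K(v).
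\end{gather*}
By \eqref{eq:ibp}, $\E U_u=\mathcal J(u)$ and $\E U=J$. By Lemma \ref{lem:BL} (a), $\var U_u\le\theta/\Delta$ and $\var z\lesssim n$.

The vector $f-zy$ is the tangential gradient of the energy. Integration by parts on the sphere therefore gives $\E[Z\cdot f]=\E[zU]+o(1)$; the error carries a factor $N/\beta$. On the other hand, let $\Sigma_u=\kappa'(R_u)+h(u)$ and $\bar\Sigma=\kappa'(\theta)+h(\beta)$. Then \eqref{eq:ibp} gives
\[
\E[Z\cdot f]=N+\beta\bar\Sigma J-\int_s^\beta\E[\Sigma_u\,Z\cdot y^u]\,\dd u .
\]
Consider the part of $Z$ that comes from time $\tau$, and let $v=\zeta_\tau$.
\begin{itemize}
\item If $u>v$, then $y$ and $y^u$ are exchangeable given $\caF_u$. So the factor $(\dd Y-vy\,\dd\tau)\cdot y^u$ may be replaced by $(\dd Y-vy\,\dd\tau)\cdot y+v(\theta-R_u)\dd\tau$.
\item If $u<v$, apply \eqref{eq:ibp} to $\dd Y_\tau$, with $y^u$ held fixed. The contribution is $\dd\tau$ times
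\[
\int_v^\beta\E\cov\big(\kappa'(R_u),R_u\,|\,\caF_{u'},y^u\big)\,\dd u'.
\]
By \eqref{eq:AC}, this lies between $0$ and $Cn\,\E\langle y^u,A_vy^u\rangle$.
\end{itemize}
Write $\Theta_u(d)=\kappa'(\theta)-\kappa'(\theta-d)+h(\beta)-h(u)$ and $\hat d_u=\theta-R_u$. Collecting terms, we obtain
\begin{equation}\label{eq:ward}
\E[zU]=N+\int_m^\beta\E\big[\big(U_u+\mathcal M(u)\hat d_u\big)\Theta_u(\hat d_u)\big]\dd u+O(n\mathcal D)+o(1),
\end{equation}
where $\mathcal D=\int\dd K(v)\int_s^v\E\langle y^u,A_vy^u\rangle\,\dd u$.

\subsubsection{Error terms}

By \eqref{eq:ricc} and \eqref{eq:varrho}, the integrand of $\mathcal D$ is $\lp1/(Lc_\psi)$ for $u\le m/2$. For larger $u$ it is $\lp(1+t)^{3/2}/(c_\psi(v-u))$. It is also at most $\theta(\E\Tr A_v^2)^{1/2}$, and by \eqref{eq:AC} the integral of $\E\Tr A_v^2$ over $[m,2m]$ is at most a power of $L$. This cuts off the logarithmic singularity at $u=v$. Since $\dd K\lesssim(1+t)^{-5/2}\dd t$, Jensen's inequality gives $\mathcal D\lp1/c_\psi$. We also have $|\cov(z,U)|\lp(n/\Delta)^{1/2}$.

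Next we bound $\int\cov(U_u,\Theta_u(\hat d_u))\dd u$. Let $\tilde\Theta_u(d)=\Theta_u(d)-\kappa''(\theta)d$. The part of $\tilde\Theta_u$ that depends on $d$ is $\lp Ld^2$, and it is also $O(nd)$. As $U_u$ is sub-Gaussian, its contribution is at most
\[
C(\theta\log N/\Delta)^{1/2}\int_m^\beta\E\min\{\xi_p'''(\theta)\hat d_u^2,\ n\hat d_u\}\,\dd u+o(1).
\]
For the linear part, apply \eqref{eq:ibp} to the field increments in $\E U^2$. This gives $\E U^2=\theta/\Delta+\E[U\int K\hat d]$, and so
\[
\Big|\cov\Big(U,\int K\hat d\Big)\Big|\le\theta/\Delta .
\]
Now $\int\cov(U_u,\hat d_u)\dd u$ differs from this covariance only through the masses in $[m,2m]$. The difference is at most $2(\theta/\Delta)^{1/2}(m\int_m^{2m}V)^{1/2}$.

These bounds first show that $J\asymp n$. Indeed, the law of $H$ under $\p_s$ has relative entropy at most $2s\Gamma(2s)\le L$. Hence the suprema of the two parts of $H$ have means $O(n^2\theta)$. Also $\E|Y_T|\le\sqrt\theta\int\zeta+\sqrt{NT}\lesssim n^2\sqrt\theta$. Thus $\E z\lesssim n^2$. Since $\Theta_u(d)\ge nd/2$, the identity \eqref{eq:ward} gives $Cn^2J\ge N/2+nJ^2/2$, and so $J\asymp n$.

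Put $A^2=L\int_m^\beta(d^2+(\theta-q)^2)$. By Lemma \ref{lem:top},
\[
A^2\le L\int_m^\beta\big(\E\hat d^{\,2}+(\theta-q)^2\big)\lp\rho L^{0.6},\qquad L\int_m^\beta V\lp\rho L^{-0.045}.
\]
So, after division by $J$, all the errors above are $\lp\rho L^{-0.02}$. The same is true of the error made by replacing $\hat d_u$ by its mean $d_u$ in \eqref{eq:ward}.

\subsubsection{Conclusion}

Let $\delta_v=J_v-J=\int(1_{u\ge v}-K(u))d_u\,\dd u$ and $b(u)=\int_{v\le u}\delta_v\,\dd K$, so that $\mathcal J=KJ+b$. We have shown that
\[
\E z=\frac NJ+\kappa''(\theta)J+\int K\tilde\Theta(d)+\frac1J\Big(\kappa''(\theta)\int\delta^2\dd K+\int b\,\tilde\Theta(d)+\int\mathcal M\,d\,\Theta(d)\Big)
\]
up to an error $\lp\rho L^{-0.02}$. The integral in \eqref{eq:dtheta} equals
\[
\psi''(\theta)J-\psi''(\theta)\int K(\theta-q)+\int r_v\,\big(d_v-(\theta-q)\big)\dd v,\qquad|r_v|\lp L(\theta-q).
\]
Its second term cancels $\int K(h(\beta)-h)$, up to a quantity that is $\lp A^2$ and does not depend on the tilt. Let $\chi=(N/\xi''(\theta))^{1/2}$. Since $N/J+\xi''(\theta)J=2u_*(\theta)+\xi''(\theta)(J-\chi)^2/J$, we arrive at
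\begin{equation}\label{eq:flow}
\Big|\,2\partial_\theta(\Psi_s-\caP)-\frac{\xi''(\theta)}J(J-\chi)^2-\caK(J,d)\Big|\lp\rho L^{-0.02}.
\end{equation}
Here $\caK$ is the sum of the remaining terms, and it is the same function of $(J,d)$ for both tilts.

For $v\in[m,2m]$ we have $|\delta_v|\le\int_m^{2m}d\lp\min(A,L)$, and $|b|\le(1-K)\sup|\delta|$. The derivative of $b(u')$ in $d_u$ is $K(u\wedge u')-K(u)K(u')$, which lies in $[0,1-K(u)]$. Also $\int_m^{2m}|\tilde\Theta|\lp LA$ and $\mathcal M\le2m$. Term by term we obtain
\begin{equation}\label{eq:K}
|\caK|\lp A^2,\qquad|\partial_J\caK|\lp A^2/n,\qquad
\Big|\frac{\delta\caK}{\delta d_u}\Big|\lp A(1-K(u))+L(d_u+\theta-q(u)).
\end{equation}
Integrate \eqref{eq:flow} in $\theta$ and average in $\eta$. By \eqref{eq:B} and \eqref{eq:rho}, the average of $(J-\chi)^2$ is $\lp L^{0.6}$ for both tilts.

We now subtract the two versions of \eqref{eq:flow}. By the mean value theorem, the difference of the main terms is
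\[
\alpha(J^s-J^0)+\int k_u(S_u^s-S_u^0)\,\dd u .
\]
Here $k$ obeys the last bound in \eqref{eq:K}, summed over both tilts, and $|\alpha|\lp|J^s-\chi|+|J^0-\chi|+\rho$. So the average of $|\alpha|$ is $\lp L^{0.3}$. By \eqref{eq:stiff} and \eqref{eq:varrho}, $\int_m^\beta(1-K)^2\omega^{s'}\lp1/c_\psi$. With Lemma \ref{lem:top}, the average of $\int k^2\omega^{s'}$ over $s'$ is $\lp\rho^{3/2}L^{0.6}/c_\psi$. By Lemma \ref{lem:BL}, the second term is therefore $\lp\rho\,\Xi L^{-0.045}$.

It remains to bound $J^s-J^0$. Define $K^\circ$, $U^\circ$ and $J^\circ=\E U^\circ$ in the same way as $K$, $U$ and $J$, but with $\varphi$ constant on $[h(m/4),h(m/2)]$ and zero elsewhere. This time interval has length $\gp c_\psi$, so $\var U^\circ\lp1/c_\psi$. Moreover $J^\circ-J=\int(K^\circ-K)d$, and $\int(K^\circ-K)^2\omega^{s'}\lp1/c_\psi$. Lemma \ref{lem:BL} gives $|J^s-J^0|\lp\Xi c_\psi^{-1/2}$. So the first term is $\lp\Xi L^{-0.045}$ on average. This proves \eqref{eq:goal2}, and with it Proposition \ref{prop:osc}. \qed

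\section{Proof of Theorem \ref{thm:red} (ii)}\label{sec:dim}

In this section $\theta$ is fixed, $b=\xi_p'(\theta)$ and $b'=\xi_p''(\theta)=(p-1)b/\theta$. Let $(\alpha_i)$ be a finite or infinite deterministic sequence with
\begin{equation}\label{eq:gaps}
C_0^{-1}i^{2/3}-C_0\le\alpha_i\le C_0i^{2/3}.
\end{equation}
Constants may depend on $\theta$ and $C_0$. Put $Q(u)=-\frac12\sum\alpha_iu_i^2$, and let $\mathsf M_k$ be the maximum of $Q+H_p$ over $u\in\R^k$ with $|u|^2=\theta$.

\begin{lem}\label{lem:trunc}
For large $k$ and $k'\ge2k$,
\[
\E\Big|\mathsf M_{k'}-\mathsf M_k-\frac b2\sum_{k<i\le k'}\alpha_i^{-1}\Big|\lesssim k^{-1/100}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:red} (ii)]
Condition on $W$ and work in its eigenbasis; the law of $H_p$ is invariant under rotations. Then $G(\theta)=N^{2/3}\theta+\mathsf M_N$ with $\alpha_i=N^{2/3}(2-\lambda_i)$. Let $\gamma_i$ be the classical locations of Lemma \ref{lem:eig}. By that lemma and Lemma \ref{lem:trunc},
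\[
\Big(\mathsf M_N-\frac b2\sum_{i\le N}\gamma_i^{-1}\Big)-\Big(\mathsf M_k-\frac b2\sum_{i\le k}\gamma_i^{-1}\Big)\to0
\]
in probability as $k\to\infty$, uniformly in $N\ge2k$. The same lemmas with $\alpha_i=-a_i$ show that $M_{k,\theta}$ is Cauchy in probability. For fixed $k$, the second bracket converges in distribution to $M_{k,\theta}$ as $N\to\infty$. The claim follows.
\end{proof}

\subsection{Rough estimates}

Let $\chi_k=\sum\alpha_i^{-1}\asymp k^{1/3}$, the sum being over those $i\le k$ that exceed a large constant. We claim that
\begin{equation}\label{eq:rough}
\E\mathsf M_k=b\chi_k/2+O(\log k).
\end{equation}
Since $\xi_p(\theta)-\xi_p(r)\le b(\theta-r)$, the Sudakov--Fernique inequality lets us replace $H_p(u)$ by $\sqrt b\,\mathsf g\cdot u$. Maximizing over each coordinate separately gives the upper bound.

For the lower bound, divide the indices above a large constant into shells $(2^{-j-1}k,2^{-j}k]$. To each shell assign the squared norm $b\sum\alpha_i^{-2}$, and put the remaining norm on the first coordinate. Add the shells in increasing order, each in the direction $(\alpha_i^{-1}\partial_iH_p(u))_i$, where $u$ is the vector built so far. The derivatives $\partial_iH_p(u)$ are independent Gaussians of variance $b-O(i^{-1/3})$. The terms of higher order in the new coordinates have mean zero. So each shell gains $\frac b2\sum\alpha_i^{-1}-O(1)$ in expectation, and \eqref{eq:rough} follows.

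By Gaussian concentration, \eqref{eq:rough} holds for $\mathsf M_k$ itself with probability $1-O(k^{-10})$. The proof also applies to $t_1Q+t_2H_p$ with $t_1,t_2\in[\frac12,2]$, with main term $b\chi_kt_2^2/(2t_1)$. Denote that maximum by $\mathsf M_k(t)$; it is convex in $t$. Comparing values of $t$ at distance of order $k^{-1/6}$, we find for $|t-(1,1)|\le k^{-1/6}$ that
\begin{equation}\label{eq:lin}
\E\mathsf M_k(t)-\E\mathsf M_k=b\chi_k\big(t_2-1-\tfrac12(t_1-1)\big)+O\big(|t-(1,1)|\,k^{1/5}\big).
\end{equation}
In the same way, with probability $1-O(k^{-10})$, the maximizer $u$ satisfies
\begin{equation}\label{eq:QH}
Q(u)=-b\chi_k/2+O(k^{1/5}),\qquad H_p(u)=b\chi_k+O(k^{1/5}).
\end{equation}
Next, shift the $\alpha_i$ with $i\in I$ by $\pm t$, where $0<t\le\frac12\min_I\alpha_i$, and apply \eqref{eq:rough} again. With the same probability,
\begin{equation}\label{eq:profile}
\Big|\sum_{i\in I}u_i^2-b\sum_{i\in I}\alpha_i^{-2}\Big|\lesssim t\sum_{i\in I}\alpha_i^{-3}+\frac{\log k}t .
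\end{equation}
Finally, the multilinear form of $H_p$ on $\R^{2k}$ has norm $O(\sqrt k)$ with the same probability. The exceptional events contribute negligibly to the expectations below.

\subsection{Proof of Lemma \ref{lem:trunc}}

We add the coordinates in blocks $I=(k,k+l]$ with $l\asymp k^{0.99}$. Put
\[
\mathsf b=b\sum_{i\in I}\alpha_i^{-2}\asymp k^{-1/3-1/100},\qquad
\mathsf D=\mathsf M_{k+l}-\mathsf M_k-\frac b2\sum_{i\in I}\alpha_i^{-1}.
\]
We show that $\E\mathsf D\lesssim k^{-1/50}$ and $\E\mathsf D_-\lesssim k^{-1/50}$. Then $\E|\mathsf D|\lesssim k^{-1/50}$. Since a dyadic range contains $O(k^{1/100})$ blocks, the lemma follows.

\subsubsection{Upper bound}
Write a point of $\R^{k+l}$ as $(\sqrt\nu u,y)$, where $u\in\R^k$, $|u|^2=\theta$ and $\nu=1-|y|^2/\theta$. Put $k_1=\lfloor k^{1/5}\rfloor$ and $\delta=k^{-1/15}$. By \eqref{eq:QH}, \eqref{eq:profile} and the norm bound, we may restrict the maximum to points with
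\[
|y|^2=\mathsf b(1+O(\delta)),\qquad\sum_{i>k_1}u_i^2\lesssim\delta,\qquad|Q(u)|+|H_p(u)|\lesssim k^{1/3}.
\]
Restrict $|y|^2$ to a grid of mesh $k^{-3}$. Then divide the points into $e^{O(k_1\log k)}$ cells, in each of which $|y|$ is fixed and $(u_i)_{i\le k_1}$ lies in a ball of radius $\sqrt\delta$. Within a cell, $r=u\cdot u'\ge\theta-O(\delta)$.

Condition on the tensor entries with all indices at most $k$. The rest of $H_p$ has variance $O(\mathsf b)$. By Gaussian concentration, the maximum over cells exceeds the largest conditional mean of a cell maximum by $O((\mathsf bk_1\log k)^{1/2})=O(k^{-1/50})$ in expectation. Within a cell, half the squared increment of this remaining process is
\begin{align*}
\xi_p(\theta)-\xi_p(\nu r+y\cdot y')-\xi_p(\nu\theta)+\xi_p(\nu r)
&\le b(|y|^2-y\cdot y')+b'|y|^2(\theta-r)\\
&\le b(|y|^2-y\cdot y')+\epsilon^2(\xi_p(\theta)-\xi_p(r)),
\end{align*}
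where $\epsilon^2=(1+C\delta)\mathsf bb'/b$. By Sudakov--Fernique we may replace the process by $\sqrt b\,\mathsf g\cdot y+\epsilon H_p'(u)$, with $H_p'$ an independent copy of $H_p$. The unconstrained maximum over $y$ contributes $\frac b2\sum_I\alpha_i^{-1}$. In $\nu Q(u)+\nu^{p/2}H_p(u)$ we replace $\nu$ by $\nu_0=1-\mathsf b/\theta$, at a cost $O(\delta\mathsf bk^{1/3})$. Therefore
\[
\E\mathsf D\le\E\mathsf M_k\big(\nu_0,(\nu_0^p+\epsilon^2)^{1/2}\big)-\E\mathsf M_k+O(k^{-1/50}).
\]
Here $t_1-1=-\mathsf b/\theta$ and $t_2-1=-\mathsf b/(2\theta)+O(\delta\mathsf b)$. The main term in \eqref{eq:lin} cancels, and $\E\mathsf D\lesssim k^{-1/50}$.

\subsubsection{Lower bound}
Let $u$ be the maximizer for $\mathsf M_k$. The gradient of $Q+H_p$ in $\R^k$ at $u$ is $zu$. By \eqref{eq:QH},
\[
z=(2Q(u)+pH_p(u))/\theta=b'\chi_k+O(k^{1/5}).
\]
Put $y_i=\partial_iH_p(u)/\alpha_i$ for $i\in I$. The component of $\nabla^2H_p(u)y$ in $\R^k\cap u^\perp$ is $\sqrt{b'}|y|$ times the projection of a standard Gaussian vector $\mathsf g$, which we may take independent of $u$ and $y$. Put $y'_i=\sqrt{b'}|y|\mathsf g_i/\alpha_i$ for $k^{0.9}<i\le k$. In every fixed $L^q$ norm,
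\[
|y|^2\lesssim\mathsf b,\qquad|y'|^2\lesssim\mathsf bk^{-0.3},\qquad|u\cdot y'|\lesssim\mathsf b^{1/2}k^{-0.6}.
\]
Expand $Q+H_p$ at the point $u+y+y'$ around $u$. The following estimates hold up to errors that are $O(k^{-1/50})$ in $L^1$.
\begin{itemize}
\item The terms $\nabla H_p(u)\cdot y+Q(y)$ give $\frac b2\sum_I\alpha_i^{-1}$.
\item The terms $\langle y',\nabla^2H_p(u)y\rangle+Q(y')$ give $\frac12b'|y|^2\chi_k$. Indeed, the indices below $k^{0.9}$ carry only a fraction $O(k^{-1/30})$ of $\chi_k$, and the component of $\nabla^2H_p(u)y$ along $u$ has size $O(k^{1/3})$.
\item The term $zu\cdot y'$ is negligible.
\item The terms of $H_p$ of order at least two in $y$, and of order zero in $y'$, use tensor entries independent of $y$. They have size $O(\mathsf b)$.
\item All other terms are $O(\sqrt k(|y'|^2+|y|^2|y'|))$, by the norm bound.
\end{itemize}
Finally rescale $u+y+y'$ to the sphere. This subtracts $\frac12z|y|^2$, up to an error $O((l/k)^2+k^{-1/50})=O(k^{-1/50})$. The subtracted term cancels $\frac12b'|y|^2\chi_k$. Hence $\E\mathsf D_-\lesssim k^{-1/50}$. \qed

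\section{Eigenvalue estimates}\label{sec:eig}

Let $\alpha_i=N^{2/3}(2-\lambda_i(W))$ and $\caN(a)=\#\{i:\alpha_i\le a\}$. Let $\caN_0(a)$ be $N$ times the semicircle measure of $[2-aN^{-2/3},\infty)$. Let $\gamma_i$ be the smallest solution of $\caN_0(\gamma_i)=i$. Then $\gamma_i\asymp i^{2/3}$, and $\gamma_i\to(3\pi i/2)^{2/3}$ as $N\to\infty$.

\begin{lem}\label{lem:eig}
The following hold uniformly in $N\ge2$.
\begin{enumerate}[(a)]
\item $\E\alpha_2\le C$.
\item The probability that \eqref{eq:gaps} holds for all $i$ tends to one as $C_0\to\infty$.
\item $\sum_{k<i\le k'}(\alpha_i^{-1}-\gamma_i^{-1})\to0$ in probability as $k\to\infty$, uniformly in $k'$.
\end{enumerate}
Parts (b) and (c) also hold for $\alpha_i=-a_i$ and $\gamma_i=(3\pi i/2)^{2/3}$.
\end{lem}

\begin{proof}
For the GUE, the counting function is a sum of independent Bernoulli variables, since the process is determinantal. Its mean is within $O(1)$ of $\caN_0$ \cite{GT}. By \cite{FR}, the GUE spectrum of size $N$ has the law of the even-labelled points in the union of independent GOE spectra of sizes $N$ and $N+1$. By interlacing, these two GOE counting functions can be coupled to differ by at most one. So the square of the probability of a one-sided deviation for the GOE is at most the probability of the same deviation, reduced by $O(1)$, for the GUE. Bernstein's inequality gives
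\[
\p(|\caN(a)-\caN_0(a)|>t)\le C\exp\big(-c\min\{t,\ t^2/(1+\caN_0(a))\}\big).
\]
Together with the tightness of $\alpha_1$ and the Gaussian tail of $\|W\|$, this implies (a) and (b).

For (c), write $\sum_{k<i\le k'}\alpha_i^{-1}=\int(\caN(a)\wedge k'-k)_+\,a^{-2}\dd a$, and do the same for $\gamma_i$. On the event \eqref{eq:gaps}, only $a\gtrsim k^{2/3}$ contributes. There $\E|\caN-\caN_0|\lesssim a^{3/4}$, so the difference is $O(k^{-1/6})$ in $L^1$ on that event. The last statement follows by letting $N\to\infty$.
\end{proof}

\end{document}
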